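\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ledot}{\,\cdot\,}
\newcommand{\bG}{\mathbf{G}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\numberwithin{equation}{section}

\begin{document}

\title[A global Strichartz estimate for the Korteweg--de Vries equation]{A global Strichartz estimate modulo solitons for the Korteweg--de Vries equation with square integrable initial data}
\author{Claude}
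\date{Autonomous unpublished manuscript}

\keywords{Korteweg--de Vries equation, soliton resolution, Strichartz estimate, xi function}
\subjclass[2020]{Primary 35Q53, 37K40; Secondary 37K15, 34L25}

\begin{abstract}
 We prove that every real solution of the Korteweg--de Vries equation with square integrable initial data obeys the $L^6_tL^\infty_x$ Strichartz estimate of the Airy equation, globally in time and with an absolute constant, once a possibly infinite sum of solitons has been subtracted.
 This is a quantitative form of soliton resolution without conditions on the size, decay or spectrum of the data.
 The main tool is a nonlinear Bessel inequality for the xi function.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the long-time behavior of real solutions of the Korteweg--de Vries equation
\begin{align}\label{eqnKdV}
  q_t = 6qq_x - q_{xxx}
\end{align}
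on the line with arbitrary initial data $q_0\in L^2(\R)$.
These solutions exist for all times and depend continuously on $q_0$; see~\cite{bo93}.
The operator $-\partial_x^2+q(\ledot,t)$ has simple negative eigenvalues $-\kappa_1^2<-\kappa_2^2<\cdots$, which do not depend on $t$.
Their number $N$ may be zero, finite or infinite, and the quantities
\begin{align}\label{eqnMass}
 M & = \int_\R q^2\,dx, & M_0 & = M-\frac{16}{3}\sum_{n=1}^N\kappa_n^3
\end{align}
are conserved and non-negative.
According to the soliton resolution conjecture, each eigenvalue should give rise to a soliton with profile
\begin{align}
 Q_{\kappa}(x) = \frac{-2\kappa^2}{\cosh^2(\kappa x)}, \qquad \kappa=\kappa_n,
\end{align}
and the rest of the solution should disperse.

For data with enough spatial decay, $N$ is finite and this picture has been confirmed by means of the inverse scattering transform~\cite{ecsc83, devezh94, grte09}.
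Eckhardt~\cite{ec23} established it for the integrable reflectionless data of~\cite{hrmemy21}, where $N$ may be infinite but no radiation is present.
Other results concern data near multi-solitons~\cite{mametsa02} or small localized data on a long finite time interval~\cite{ifkota23}.
A general potential in $L^2(\R)$ may have infinitely many negative eigenvalues as well as singular spectrum embedded in the positive half-line.
An inverse scattering transform for this class appeared recently in~\cite{ist26}, but we are not aware of a published proof of soliton resolution in it, or of a global space-time bound.
For the Benjamin--Ono equation, soliton resolution has been obtained from an explicit solution formula~\cite{gagemi26, gage26, pati26}.
The closest space-time bounds that we know of are those of Ifrim and Tataru~\cite{ifta23} for defocusing cubic equations, which have no solitons.

We will show in Theorem~\ref{thmMain} that, for almost every $t$, there are positions $x_n(t)$ such that
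\begin{align}\label{eqnMain}
 \biggl\|q(\ledot,t)-\sum_{n=1}^N Q_{\kappa_n}(\ledot-x_n(t))\biggr\|_{\infty} & \leq \ell(t), & \|\ell\|_{L^6(\R)} & \leq C\|q_0\|_2,
\end{align}
where $C$ is an absolute constant.
Without the solitons, this is the Strichartz estimate for the Airy equation~\cite{kepove91}.
Here it holds for a quadratic equation, for data of any size and for any number of solitons.
It also covers all times, not only large ones: the solution is within $\eps$ of a sum of its solitons outside a set of times of measure at most $C^6\|q_0\|_2^6\eps^{-6}$, whatever collisions or refocusing may occur.
For $q_0\in H^1(\R)$, it follows that the distance to the sums of solitons tends to zero as $t\to\pm\infty$.
Unlike~\cite{ec23}, we do not give a formula for the positions.
There is, however, a canonical version of~\eqref{eqnMain} in terms of the real normalized eigenfunctions $\psi_n$: Theorem~\ref{thmRad} states that
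\begin{align}\label{eqnRad}
 \int_\R \biggl\|q(\ledot,t)+4\sum_{n=1}^N\kappa_n\psi_n(\ledot,t)^2\biggr\|_\infty^6dt \leq CM_0^2M.
\end{align}
The function inside the norm is the radiation term in the trace formula of Deift and Trubowitz~\cite{detr79}.

Since these bounds are uniform, it is enough to work with rapidly decaying solutions.
We measure the radiation at a point $(x,t)$ by the xi function of Gesztesy and Simon~\cite{gesi96}.
That it should be small at most times is in the spirit of Remling's theorem on reflectionless limit points~\cite{re07}, whose extension to time evolutions is discussed in~\cite{ko13, re15}.
The key step is a Bessel inequality for the xi function along chains of points in space-time.
We obtain it by inserting point interactions at these points, even though they belong to different times, and observing that the resulting transmission coefficient still has modulus at most one.
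The use of this bound together with trace formulas goes back to Deift and Killip~\cite{deki99}.
Section~\ref{secHN} contains the required function theory.
In Section~\ref{secRD} we derive the Bessel inequality and combine it with a counting argument of Erd\H{o}s--Szekeres type and the iteration of Bourgain and Guth~\cite{bogu11}.
Section~\ref{secDE} turns squared eigenfunctions into solitons, and the main results are proved in Section~\ref{secSI}.
Implicit constants in $\lesssim$ and $O(\ledot)$ are absolute, or depend only on the implicit constants in the hypotheses.

\section{Herglotz--Nevanlinna functions}\label{secHN}

In this section we write $\zeta=s+\I y$.
A function will be called {\em regular} if it is continuous on the half-disc $\{|\zeta|\leq 8,\ y\geq0\}$ and holomorphic in its interior.
If $g$ is a regular Herglotz--Nevanlinna function with $\im g(\I)=1$, then its integral representation shows that on this half-disc
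\begin{align}\label{eqnHN}
 \im g(\zeta) & \gtrsim y, & |g(\zeta)-\re g(\I)| & \lesssim \frac{1}{y}, & \int_{-8}^8\im g(s)\,ds & \lesssim 1.
\end{align}
We will also use the following standard fact~\cite[Section~3.1]{ho90}.
If $F$ is holomorphic on $(-r,r)\times(0,\frac12)$, where $r\leq3$, and $|F(\zeta)|\leq y^{-m}$ there, then
\begin{align}\label{eqnBV}
 \limsup_{y\downarrow0}\biggl|\int \varphi(s)F(s+\I y)\,ds\biggr| \leq C_m\|\varphi\|_{C^{m+1}}, \qquad \varphi\in C_c^\infty(-r,r).
\end{align}

\begin{lemma}\label{lemDecay}
 Let $F$ be regular with $\int_{-8}^8|\im F(s)|\,ds\lesssim1$ and
 \begin{align}\label{eqnExpBound}
  \log|F(\zeta)| \leq B+\int_\R\frac{d\nu(\lambda)}{|\lambda-\zeta|}-Dy,
 \end{align}
 where $B\geq1$ and $\nu$ is a positive measure with $\nu(\R)\leq B$.
 If $D/B$ is large enough, then $|F(\zeta)|\lesssim y^{-1}\E^{-Dy^2/10}$ for $|s|\leq4$ and $0<y\leq3$.
\end{lemma}

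\begin{proof}
 The function
 \begin{align*}
  \mathcal{C}F(\zeta) = \frac{1}{\pi}\int_{-8}^8\frac{\im F(\lambda)}{\lambda-\zeta}\,d\lambda
 \end{align*}
 is $O(1/y)$, and $F-\mathcal{C}F$ extends by reflection to the disc $|\zeta|<8$.
 By~\eqref{eqnExpBound}, the area integral of $\log^+|F-\mathcal{C}F|$ over this disc is $O(B)$.
 Subharmonicity thus gives $|F(\zeta)|\leq \E^{CB}/y$ for $|\zeta|\leq7$.

 Fix $s_0\in[-4,4]$ and put $F_1(\zeta)=F(\zeta)\E^{-D(\zeta-s_0)^2/10}$.
 On the semicircle $|\zeta-s_0|=3$, the second factor has modulus $\E^{-D(9-2y^2)/10}$.
 Using the bound just found for $y\leq1$ and $\log|F|\leq2B-D$ for $y\geq1$, we see that $|F_1|\lesssim1/y$ there.
 Since $|\im F_1|\leq|\im F|$ on the real axis, we also have $|\mathcal{C}F_1|\lesssim1/y$.
 Hence
 \begin{align*}
  \bigl(9-(\zeta-s_0)^2\bigr)(F_1-\mathcal{C}F_1)(\zeta)
 \end{align*}
 is $O(1)$ on the circle $|\zeta-s_0|=3$, and therefore inside it.
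 This yields $|F_1(s_0+\I y)|\lesssim1/y$, which is the claim.
\end{proof}

Let $g$ be a regular Herglotz--Nevanlinna function without zeros on $[-8,8]$.
We compare two ways of measuring how far it is from being purely imaginary on the real axis.
The first is
\begin{align}
 b(g) = \sup\biggl|\int\varphi(s)\biggl(\frac{\arg g(s)}{\pi}-\frac12\biggr)ds\biggr| \leq 1,
\end{align}
where the supremum is over all $\varphi\in C_c^\infty(-1,1)$ with $\|\varphi\|_{C^{12}}\leq1$.
For the second, we fix $w\in C_c^\infty(-3,3)$ with $0\leq w\leq1$ and $w=1$ on $[-2,2]$, write $\hat g=g/|g(\I)|$ and set
\begin{align}
 \eps(g)^2 = \sum_{m\in\Z}\frac{1}{(1+m^2)^{9}}\biggl|\int \E^{\I ms}w(s)\re\hat g(s)\,ds\biggr|^2.
\end{align}

\begin{lemma}\label{lemArg}
 One has $b(g)\lesssim\eps(g)$.
\end{lemma}

\begin{proof}
 We may assume that $\eps=\eps(g)$ is small.
 Applying~\eqref{eqnHN} to multiples of $g$ and $-1/g$ gives $y\lesssim|\hat g|\lesssim1/y$.
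 By duality between $H^9$ and $H^{-9}$ on the circle, the function
 \begin{align*}
  v(\zeta) = \frac{1}{\pi\I}\int\frac{w(\lambda)\re\hat g(\lambda)}{\lambda-\zeta}\,d\lambda
 \end{align*}
 satisfies $|v|\lesssim\eps y^{-10}$ for $|\zeta|\leq2$.
 The function $u=-\I(\hat g-v)$ has real boundary values on $(-2,2)$ and so extends to the disc $|\zeta|<2$.
 There it obeys $|u|\lesssim|y|^{-10}$ and $\re u\geq-C\eps|y|^{-10}$.
 As $\log|u|$ is subharmonic, these functions $u$ form a normal family.
 Any limit with $\eps\to0$ has non-negative real part, is real at zero and has modulus one at $\I$, so that its real part is strictly positive.
 Consequently $1\lesssim\re u\leq|u|\lesssim1$ for $|\zeta|\leq\frac32$ when $\eps$ is small.

 Now consider $F=\log(-\I\hat g)-\log u$ on $(-1,1)\times(0,\frac12)$.
 Where $\eps y^{-10}$ is below a small constant, we have $|F|\lesssim\eps y^{-10}$.
 Elsewhere $|F|\lesssim\log(1/y)\lesssim\eps y^{-11}$.
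 Since $\im F=\arg g-\pi/2$ on $(-1,1)$, the claim follows from~\eqref{eqnBV}.
\end{proof}

We can now prove the Bessel inequality in an abstract form.

\begin{theorem}\label{thmBessel}
 Let $\bG$ be a symmetric $n\times n$ matrix of regular functions whose diagonal entries $g_j$ are Herglotz--Nevanlinna functions without zeros on $[-8,8]$ and with $\im g_j(\I)=1$.
 Suppose that there is a continuous function $\gamma\geq0$ such that
 \begin{align}\label{eqnHypG}
  \im\bG(s) & \geq0, & \log|\det(1+\alpha\bG(s))| & \geq-\gamma(s)
 \end{align}
 for all $s\in[-8,8]$ and all real diagonal matrices $\alpha$.
 Suppose also that for $i\not=j$ the entry $\bG_{ij}$ satisfies~\eqref{eqnExpBound} with $|i-j|D$ in place of $D$ and some measure of mass at most $B$.
 If $D/B$ exceeds an absolute constant, then
 \begin{align}
  \sum_{j=1}^n b(g_j)^2 \lesssim \int_{-3}^3\gamma(s)\,ds.
 \end{align}
\end{theorem}

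\begin{proof}
 Put $R_j=\re g_j(\I)$ and $K=\bG-\diag(R_j)$.
 On the real axis one has $|\im\bG_{ij}|\leq\im g_i+\im g_j$, so that Lemma~\ref{lemDecay} applies to the off-diagonal entries.
 By Schur's test, the off-diagonal part of $K$ has norm $O(D^{-1}y^{-3})$ on the triangle with base $[-4,4]$ and base angles $\pi/6$.
 Together with~\eqref{eqnHN}, this gives $\|K\|\lesssim y^{-3}$ and $\im K\geq cy-CD^{-1}y^{-3}$ on the triangle.
 The function
 \begin{align*}
  h(\zeta)=\im\bigl((4-\zeta)^{-3}-(4+\zeta)^{-3}\bigr)
 \end{align*}
 is harmonic and non-negative in the triangle and at least $y^{-3}/8$ on its upper sides.
 Since $\im K\geq0$ on the base, the maximum principle yields $\im K\geq cy-8CD^{-1}h$.
 The rectangle $(-3,3)\times(0,\frac12)$ lies in the triangle and $h\lesssim y$ there.
 For large $D$, we therefore have $\im K\gtrsim y$ on this rectangle, and hence $-\im K^{-1}\gtrsim y^7$.

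 Let $\beta$ be a real diagonal matrix.
 The last bound shows that
 \begin{align*}
  \|K(1+\tau\beta K)^{-1}\| = \|(K^{-1}+\tau\beta)^{-1}\| \lesssim y^{-7}, \qquad \tau\in\R.
 \end{align*}
 By Taylor's formula, $\log|\det(1+\beta K)|-\re\tr\beta K$ is the real part of
 \begin{align*}
  -\int_0^1(1-\tau)\tr\Bigl[\bigl(\beta K(1+\tau\beta K)^{-1}\bigr)^2\Bigr]d\tau,
 \end{align*}
 which is holomorphic on the rectangle and $O(y^{-14}\tr\beta^2)$.

 Given $\tau_j\in[-\frac12,\frac12]$, choose $\alpha_j=\tau_j/|g_j(\I)|$ and $\beta_j=\alpha_j/(1+\alpha_jR_j)$.
 Then $\beta_j=\alpha_j+O(\tau_j^2)$ and
 \begin{align*}
  \det(1+\alpha\bG)=\det(1+\beta K)\prod_{j}(1+\alpha_jR_j).
 \end{align*}
 Let $\omega\in C_c^\infty(-3,3)$ be non-negative and not identically zero, and set $\sigma_j=\int\omega\re\hat g_j\,ds$.
 By~\eqref{eqnHN} and~\eqref{eqnBV}, both $\sigma_j$ and $\int\omega K_{jj}\,ds$ are $O(\|\omega\|_{C^2})$.
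 We now integrate the second inequality in~\eqref{eqnHypG} against $\omega$.
 Using $\log(1+\alpha_jR_j)\leq\alpha_jR_j$ and~\eqref{eqnBV} once more, we obtain
 \begin{align*}
  -\int\omega\gamma\,ds \leq \sum_j\tau_j\sigma_j+C\|\omega\|_{C^{15}}\sum_j\tau_j^2.
 \end{align*}
 After enlarging $C$, the choice $\tau_j=-\sigma_j/(2C\|\omega\|_{C^{15}})$ is admissible and gives
 \begin{align*}
  \sum_j\sigma_j^2 \lesssim \|\omega\|_{C^{15}}\int\omega\gamma\,ds.
 \end{align*}
 Taking for $\omega$ the functions $w$, $w(1+\cos ms)$ and $w(1+\sin ms)$ and summing over $m$, we find $\sum_j\eps(g_j)^2\lesssim\int_{-3}^3\gamma\,ds$.
 Lemma~\ref{lemArg} completes the proof.
\end{proof}

\section{Rapidly decaying solutions}\label{secRD}

In this section, $q$ is a nonzero real Schwartz class solution of~\eqref{eqnKdV}.
We first collect the classical facts that will be needed; see~\cite{detr79, zafa71}.
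Write $p=(x,t)$ and $z=k^2$, where $k\not=0$ lies in the closed upper half-plane.
The solutions of the Lax system
\begin{align}\label{eqnLax}
 -\phi_{xx}+q\phi & = z\phi, & \phi_t & = (2q+4z)\phi_x-q_x\phi
\end{align}
form a two-dimensional space, on which the Wronskian $W(\phi,\psi)=\phi\psi_x-\phi_x\psi$ does not depend on $p$.
The Jost solutions $\phi_\pm$ in this space satisfy $\phi_\pm(p)\sim\E^{\pm\I\theta(p)}$ as $x\to\pm\infty$, where $\theta(p)=kx+4k^3t$.
One has $W(\phi_-,\phi_+)=2\I k\,a(k)$, where $1/a$ is the transmission coefficient.
For $k>0$,
\begin{align}\label{eqnScat}
 \phi_- & = a\bigl(\overline{\phi_+}+r\phi_+\bigr), & |r|^2 & = 1-|a|^{-2}<1,
\end{align}
and $r$ decays rapidly as $k\to\infty$.
The normalized eigenfunctions $\psi_n$ solve~\eqref{eqnLax} with $z=-\kappa_n^2$.

For a real Schwartz function $v$ with inverse transmission coefficient $a_v$, the Poisson--Jensen formula and the first two trace formulas of~\cite{zafa71} can be written as
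\begin{align}\label{eqnTrace}
 \log|a_v(k)| & = \re\biggl[\frac{\I}{2k}\biggl(\int_\R v\,dx-\int_\R\frac{d\rho_v(\lambda)}{\lambda-z}\biggr)\biggr], & \rho_v(\R) & \leq\frac14\int_\R v^2\,dx
\end{align}
for $k$ in the open first quadrant.
Here the positive measure $\rho_v$ has density $\frac2\pi\sqrt\lambda\log|a_v(\sqrt\lambda)|$ on $(0,\infty)$, and each eigenvalue $-\kappa^2$ contributes the density $2\sqrt{-\lambda}$ on $(-\kappa^2,0)$.
By approximation in $L^1\cap L^2$, a representation~\eqref{eqnTrace} with some positive measure also holds when $v$ is a Schwartz function cut off to a half-line.
The measure $\rho=\rho_{q(\ledot,t)}$ is independent of $t$, and $4\rho((0,\infty))=M_0$.

For two points $p$ and $p'$, which may belong to different times, we define
\begin{align}
 G(z;p,p') = \frac{\I\,\phi_-(p)\phi_+(p')}{2k\,a(k)}.
\end{align}
Then $g(z;p)=G(z;p,p)$ is the diagonal Green's function, which is a Herglotz--Nevanlinna function of $z$.
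By~\eqref{eqnScat}, it has no zeros on $(0,\infty)$.
We denote by
\begin{align}
 \xi(\lambda;p) = \frac1\pi\arg g(\lambda+\I0;p)-\frac12\mathbf{1}_{(0,\infty)}(\lambda)
\end{align}
the xi function minus its value for the zero potential.
It is bounded by $\frac12|r(\sqrt\lambda)|$ for $\lambda>0$ and thus integrable.
One has~\cite{gesi96}
\begin{align}\label{eqnXi}
 g(z;p) & = \frac{\I}{2k}\exp\int_\R\frac{\xi(\lambda;p)}{\lambda-z}\,d\lambda, & q(p) & = -2\int_\R\xi(\lambda;p)\,d\lambda.
\end{align}

\begin{lemma}\label{lemDet}
 Let $p_1,\ldots,p_n$ be arbitrary points and let $\bG$ be the symmetric matrix with $\bG_{ij}=G(z;p_i,p_j)$ for $i\leq j$.
 If $k>0$, then $\im\bG\geq0$ and $|a\det(1+\alpha\bG)|\geq1$ for every real diagonal matrix $\alpha$.
\end{lemma}

\begin{proof}
 For a real vector $v$ and $\Phi=\sum_jv_j\phi_+(p_j)$, it follows from~\eqref{eqnScat} that $2k\,v^T(\im\bG)v=|\Phi|^2+\re(r\Phi^2)\geq0$.

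 Let $s_j$ be the real solution of~\eqref{eqnLax} with value zero and $x$-derivative one at $p_j$, so that $W(\phi,s_j)=\phi(p_j)$.
 The maps $S_j\phi=\phi+\alpha_j\phi(p_j)s_j$ are real and preserve the Wronskian.
 Therefore $\phi=S_n\cdots S_1\phi_-$ satisfies $W(\overline\phi,\phi)=-2\I k$.
 Writing $\phi=A_1\overline{\phi_+}+A_2\phi_+$, we get $|A_1|^2-|A_2|^2=1$ and $W(\phi,\phi_+)=2\I kA_1$.
 On the other hand, multiplying out gives
 \begin{align*}
  2\I kA_1 = 2\I ka-\sum_{m\geq1}\sum_{j_1<\cdots<j_m}\alpha_{j_1}\cdots\alpha_{j_m}\,\phi_-(p_{j_1})\phi_+(p_{j_m})\prod_{l=1}^{m-1}s_{j_l}(p_{j_{l+1}}).
 \end{align*}
 Here $2\I ka\,s_i(p_j)=\phi_-(p_i)\phi_+(p_j)-\phi_+(p_i)\phi_-(p_j)$.
 Recall that an $m\times m$ matrix with entries $u_{\min(i,j)}v_{\max(i,j)}$ has determinant $u_1v_m\prod_l(u_{l+1}v_l-u_lv_{l+1})$.
 Applying this to the principal minors of $\bG$, we find $A_1=a\det(1+\alpha\bG)$.
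\end{proof}

For $\mu\in[\frac12,5]$ and $0<\delta\leq\frac1{100}$, the radiation at $p$ with energy near $\mu$ is measured by
\begin{align}
 b(\mu,\delta;p) = \sup\biggl|\int\varphi\Bigl(\frac{\lambda-\mu}{\delta}\Bigr)\xi(\lambda;p)\,d\lambda\biggr| \leq\delta,
\end{align}
where again $\varphi\in C_c^\infty(-1,1)$ and $\|\varphi\|_{C^{12}}\leq1$.
Linear waves with this energy move at velocity $-12\mu$.
Accordingly, for $p'=(x',t')$ we write $p\prec_\mu p'$ if
\begin{align}\label{eqnOrder}
 x'-x+12\mu(t'-t) & \geq200\delta|t'-t|+R, & R & = \frac{A}{\delta}\biggl(\log\frac1\delta+\frac M\delta\biggr),
\end{align}
where $A$ is a large absolute constant.
This is a strict partial order.

\begin{theorem}\label{thmChain}
 If $p_1\prec_\mu\cdots\prec_\mu p_n$, then
 \begin{align}
  \sum_{j=1}^nb(\mu,\delta;p_j)^2 \lesssim \delta\,\rho([\mu-3\delta,\mu+3\delta]).
 \end{align}
\end{theorem}

\begin{proof}
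 Let $p=p_i$ and $p'=p_j$ with $i<j$.
 Put $X=x'-x$, $T=t'-t$ and $\Delta=X+12\mu T$, so that $\Delta\geq200\delta|T|+(j-i)R$.
 We estimate $G(z;p,p')$ for $|z-\mu|\leq8\delta$ and $\im z>0$.

 Let $a_-$ and $a_+$ be the inverse transmission coefficients of $q(\ledot,t)\mathbf{1}_{(-\infty,x)}$ and $q(\ledot,t')\mathbf{1}_{(x',\infty)}$.
 The Weyl functions $m_-=-(\partial_x\phi_-/\phi_-)(p)$ and $m_+=(\partial_x\phi_+/\phi_+)(p')$ have positive imaginary parts, and
 \begin{align*}
  \phi_-(p) & = \frac{2\I k\,a_-}{m_-+\I k}\E^{-\I\theta(p)}, & \phi_+(p') & = \frac{2\I k\,a_+}{m_++\I k}\E^{\I\theta(p')}.
 \end{align*}
 Since $|m_\pm+\I k|\geq\re k$ and $\int q\,dx$ is conserved, \eqref{eqnTrace} gives
 \begin{align*}
  \log|G(z;p,p')| \leq C+\int\frac{d\nu(\lambda)}{|\lambda-z|}+2\im k\,|P(p')-P(p)|-\im\bigl(\theta(p')-\theta(p)\bigr),
 \end{align*}
 where $P(x,t)=\int_x^\infty q(\ledot,t)$ and $\nu$ is a positive measure with $\nu(\R)\leq M$.
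 For the last term we have
 \begin{align*}
  \im\bigl(\theta(p')-\theta(p)\bigr) = \im k\,\bigl(X+4(|z|+2\re z)T\bigr) \geq \im k\,(\Delta-96\delta|T|) \geq \frac{\Delta}{2}\im k.
 \end{align*}
 Next, $P_x=-q$ and $P_t=q_{xx}-3q^2$.
 Set $L=|X|+|T|$ and note that $1\leq L\lesssim\Delta/\delta$.
 Mollifying $P$ in $x$ on the scale $L$ changes it by $O(\sqrt{ML})$, and the first derivatives of the mollified function are $O(\sqrt{M/L}+M/L)$.
 Thus $|P(p')-P(p)|\lesssim\sqrt{M\Delta/\delta}+M$, which is at most $\Delta/8$ if $A$ is large.
 As $\im k\geq\frac15\im z$, we arrive at
 \begin{align}\label{eqnGBound}
  \log|G(z;p_i,p_j)| \leq C+\int\frac{d\nu(\lambda)}{|\lambda-z|}-\frac{(j-i)R}{20}\im z.
 \end{align}

 For $\lambda_0=C(1+M^{2/3})$, the Born series gives $\im g(\I\lambda_0;p)\gtrsim\lambda_0^{-1/2}$ at every point $p$.
 The integral representation of $g$ then shows that $\im g(\mu+\I\delta;p)\gtrsim\delta/(1+M)$.
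 Now take the matrix from Lemma~\ref{lemDet} at $z=\mu+\delta\zeta$ and multiply it on both sides by the diagonal matrix with entries $(\im g(\mu+\I\delta;p_j))^{-1/2}$.
 By Lemma~\ref{lemDet} and~\eqref{eqnGBound}, the result satisfies the hypotheses of Theorem~\ref{thmBessel} with
 \begin{align*}
  \gamma(s) & = \log\bigl|a\bigl(\sqrt{\mu+\delta s}\bigr)\bigr|, & B & = C\biggl(\log\frac1\delta+\frac M\delta\biggr), & D & = \frac{\delta R}{20},
 \end{align*}
 provided that $A$ is large.
 Its diagonal entries have $b(g_j)=b(\mu,\delta;p_j)/\delta$, and the claim follows.
\end{proof}

We next sum over all positive energies.
For $n\in\Z$, let
\begin{align}
 \beta_n(t) & = \sup_{x,\varphi}\biggl|\int\varphi(2^{-n}\lambda)\xi(\lambda;x,t)\,d\lambda\biggr|, & \Lambda(t) & = \sum_{n\in\Z}\beta_n(t),
\end{align}
where $x\in\R$ and $\varphi\in C_c^\infty(1,4)$ with $\|\varphi\|_{C^{12}}\leq1$.

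\begin{theorem}\label{thmLambda}
 One has $\int_\R\Lambda(t)^6dt\lesssim M_0^2M$.
\end{theorem}

\begin{proof}
 Put $h_n=\min(2^n,2^{n/4}M^{1/2})$ and $m_n=\rho([2^{n-2},2^{n+3}])$.
 We will show that
 \begin{align}\label{eqnDyadic}
  \beta_n & \lesssim h_n, & \int_\R h_n^{1/2}\beta_n^{11/2}\,dt & \lesssim m_n^2M.
 \end{align}
 This suffices.
 Indeed, $Y=\sum_nh_n^{1/2}\beta_n^{11/2}$ then has integral $O(M_0^2M)$.
 Moreover, $\beta_n\lesssim\min(h_n,Y^{2/11}h_n^{-1/11})$ and $h_n$ grows geometrically, so that $\Lambda\lesssim Y^{1/6}$.

 Both bounds in~\eqref{eqnDyadic} are invariant under the scaling $q\mapsto\sigma^2q(\sigma x,\sigma^3t)$, so we may take $n=0$.
 Theorem~\ref{thmChain} for a single point gives
 \begin{align}\label{eqnSingle}
  b(\mu,\delta;p) \lesssim \min\bigl(\delta,\sqrt{M\delta}\bigr),
 \end{align}
 and the first bound follows by a partition of unity.

 For the second one, fix $\delta$ and two energies with $|\mu-\mu'|\geq100\delta$.
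 If two points are incomparable for both $\prec_\mu$ and $\prec_{\mu'}$, then subtracting the corresponding inequalities shows that their times differ by less than $R/\delta$.
 Consider a finite set of points whose times differ by at least $R/\delta$ and at which both $b(\mu,\delta;\ledot)$ and $b(\mu',\delta;\ledot)$ exceed $\sigma>0$.
 Label each point by the lengths of the longest chains in this set that end there, one for each of the two orders.
 Any two points are comparable in one of the orders and so have different labels.
 By Theorem~\ref{thmChain}, the number of points is therefore $O(\delta^2\sigma^{-4}\rho(I)\rho(I'))$, where $I$ and $I'$ are the intervals of radius $3\delta$ around $\mu$ and $\mu'$.
 It follows that the set of times at which such a point exists has measure
 \begin{align}\label{eqnWeak}
  \lesssim \sigma^{-4}\biggl(\log\frac1\delta+\frac M\delta\biggr)\rho(I)\rho(I').
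 \end{align}

 Let $J$ be a large integer and $\delta_j=J^{-j}/100$.
 Set $\Gamma_0=\delta_0\Z\cap[1,4]$ and let $\Gamma_{j+1}$ consist of the points of $\delta_{j+1}\Z$ within distance $\delta_j$ of $\Gamma_j$.
 All these sets lie in $[\frac12,5]$.
 Define
 \begin{align*}
  b_j(p) & = \max_{\mu\in\Gamma_j}b(\mu,\delta_j;p), & c_j(p) & = \max_{\substack{\mu,\mu'\in\Gamma_j\\|\mu-\mu'|\geq100\delta_j}}\min\bigl(b(\mu,\delta_j;p),b(\mu',\delta_j;p)\bigr).
 \end{align*}
 A partition of unity bounds $b(\mu,\delta_j;p)$ by $C_1$ times the sum of the $2J+1$ terms $b(\mu',\delta_{j+1};p)$ with $|\mu'-\mu|\leq\delta_j$, where $C_1$ does not depend on $J$.
 Apart from the largest term and at most $198$ of its neighbors, each of these terms is at most $c_{j+1}(p)$.
 Hence
 \begin{align*}
  b_j \leq 199C_1b_{j+1}+(2J+1)C_1c_{j+1}.
 \end{align*}
 We fix $J$ with $199C_1\leq J^{1/20}$ and iterate.
 Since $b_j\leq\delta_j$, this gives
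 \begin{align*}
  \beta_0(t) \lesssim \sup_xb_0(x,t) \lesssim \sum_{j\geq1}\delta_j^{-1/20}c_j^*(t), \qquad c_j^*(t)=\sup_xc_j(x,t).
 \end{align*}
 Summing~\eqref{eqnWeak} over $\mu,\mu'\in\Gamma_j$ and using~\eqref{eqnSingle}, we get
 \begin{align*}
  \int_\R(c_j^*)^{11/2}dt \lesssim m_0^2\biggl(\log\frac1{\delta_j}+\frac M{\delta_j}\biggr)\min\Bigl(\delta_j,\sqrt{M\delta_j}\Bigr)^{3/2} \lesssim m_0^2Mh_0^{-1/2}\delta_j^{1/2}.
 \end{align*}
 As $\frac1{11}>\frac1{20}$, Minkowski's inequality yields the second bound in~\eqref{eqnDyadic}.
\end{proof}

From now on, we write $V_n=4\kappa_n\psi_n^2$.

\begin{corollary}\label{corV}
 For every $t\in\R$ and $\ell>\Lambda(t)$, one has uniformly in $x$ that
 \begin{align}\label{eqnV}
  \biggl|q+\sum_nV_n\biggr| & \lesssim\ell, & \sum_{\kappa_n^2\leq\ell}V_n & \lesssim\ell.
 \end{align}
\end{corollary}

\begin{proof}
 Write the exponential in~\eqref{eqnXi} as $F_-(z)F_+(z)$, where $F_\pm$ comes from the integral over $\pm\lambda>0$.
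 On the negative half-line, $\xi$ is a step function with values in $\{0,1\}$.
 Thus $F_-$ is a rational Herglotz--Nevanlinna function, which is positive on $(0,\infty)$.
 It has the form
 \begin{align*}
  F_-(z) & = 1-\sum_n\frac{\nu_n}{\kappa_n^2+z}, & \sum_n\nu_n & = \int_{-\infty}^0\xi\,d\lambda, & \sum_n\frac{\nu_n}{\kappa_n^2} & \leq1,
 \end{align*}
 with $\nu_n\geq0$.
 Comparing residues in~\eqref{eqnXi} gives $V_n=2\nu_nF_+(-\kappa_n^2)$.

 A dyadic partition of unity shows that $|\int_0^\infty\xi\,d\lambda|\lesssim\ell$ and $|\log F_+(-s)|\lesssim\ell/s$ for $s>0$.
 Using $|\xi|\leq\frac12$ instead for the pieces with $2^n\leq\ell$, we also get $\log F_+(-s)\leq\frac12\log(1+4\ell/s)+C$.
 Together these give $|F_+(-s)-1|\lesssim\ell/s$ for all $s>0$, so that $\sum_n|V_n-2\nu_n|\lesssim\ell$.
 The claims now follow from the second formula in~\eqref{eqnXi} and from $\sum_{\kappa_n^2\leq\ell}\nu_n\leq\ell$.
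\end{proof}

Interactions between solitons are controlled by a functional of the type used by Planchon and Vega~\cite{plve09}.

\begin{lemma}\label{lemInter}
 For all $i$ and $j$, one has $12|\kappa_i^2-\kappa_j^2|\iint_{\R^2}\psi_i^2\psi_j^2\,dx\,dt\leq1$.
\end{lemma}

\begin{proof}
 By~\eqref{eqnLax}, we have $\partial_t\psi_n^2=\partial_x(4\psi_n'^2-(8\kappa_n^2+2q)\psi_n^2)$, where primes denote $x$-derivatives.
 The quantity $\iint_{x<y}\psi_i(x)^2\psi_j(y)^2dx\,dy$ takes values in $[0,1]$ and has time derivative
 \begin{align*}
  8(\kappa_j^2-\kappa_i^2)\int_\R\psi_i^2\psi_j^2\,dx+4\int_\R(\psi_i'\psi_j-\psi_i\psi_j')(\psi_i\psi_j)'\,dx.
 \end{align*}
 Since $(\psi_i'\psi_j-\psi_i\psi_j')'=(\kappa_i^2-\kappa_j^2)\psi_i\psi_j$, this equals $12(\kappa_j^2-\kappa_i^2)\int\psi_i^2\psi_j^2\,dx$.
\end{proof}

\section{Nearly decoupled eigenfunctions}\label{secDE}

Time plays no role in this section.
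Since eigenvalues may be arbitrarily close to each other, we will treat them in groups, which leads to a vector version of the soliton equation.
For vectors $u,v\in\R^n$, we write $|u\wedge v|^2=|u|^2|v|^2-(u\cdot v)^2$.

\begin{lemma}\label{lemODE}
 Let $u\in H^2(\R;\R^n)$ satisfy $|u|\lesssim1$, $|u\wedge u'|\lesssim\eps$ and
 \begin{align}\label{eqnODE}
  \bigl|u''-(1-2|u|^2)u\bigr| & \lesssim\eps|u|+f, & \|f\|_2 & \lesssim\eps^2,
 \end{align}
 as well as $\int(e\cdot u)^2dx\leq3$ for all unit vectors $e$.
 If $\eps$ is small enough, independently of $n$, then there is a finite set $Z\subset\R$ such that the following holds with $d=\dist(\ledot,Z)$ and $L=\log(1/\eps)$:
 \begin{enumerate}
  \item[(a)] One has $|u|+|u'|\lesssim\E^{-d}+\eps^2$ everywhere, and $|u|+|u'|\gtrsim\E^{-d}$ where $d\leq\frac74L$.
  \item[(b)] Distinct points of $Z$ have distance at least $L-C$.
  \item[(c)] One has $|u|^2=\sech^2d+O(\eps)$.
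 \end{enumerate}
\end{lemma}

\begin{proof}
 Below, $o(1)$ refers to $\eps\to0$.
 On an interval of fixed length, $u$ differs by $o(1)$ in $C^1$ from the solution of $u''=(1-2|u|^2)u$ with the same Cauchy data, and that solution stays in a plane.
 After rotation, any local limit of translates of $u$ is therefore a planar solution, which is square integrable by the last hypothesis.
 Its energy and angular momentum vanish, so that it is zero or a translate of $e\sech x$ for a unit vector $e$.
 Let $Z$ contain one maximum point of $|u|$ from each component of $\{|u|>\frac12\}$.
 Then the gaps in $Z$ tend to infinity as $\eps\to0$, and $u(x_l+s)=e_l\sech s+o(1)$ in $C^1_{\mathrm{loc}}$ for $x_l\in Z$ with unit vectors $e_l$.
 Moreover, $|u|\leq\frac1{10}$ where $d\geq s_0$, for an absolute constant $s_0$.

 With $F=u''-u$, we have $u=-\frac12\E^{-|\cdot|}*F$ and $|F|\leq0.19|u|+C\mathbf{1}_{d\leq s_0}+Cf$.
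 Iterating gives $|u|\lesssim\E^{-0.9d}+\eps^2$, and hence
 \begin{align}\label{eqnF}
  |F| \lesssim \E^{-2.7d}+\eps\E^{-0.9d}+\eps^3+f.
 \end{align}
 One more convolution proves the upper bound in~(a), since $\eps\E^{-0.9d}\leq\E^{-d}+\eps^{10}$.

 The derivative of $\E^s(u\mp u')(x_l\pm s)$ is $-\E^sF(x_l\pm s)$.
 Suppose that $d(x_l\pm s)=s\leq\frac74L$.
 By~\eqref{eqnF}, the integral of this derivative from any $s_1\in[0,s]$ to $s$ is $O(\E^{-s_1}+\eps^{1/4})$.
 Combined with the local convergence, this shows that
 \begin{align}\label{eqnTail}
  \E^s(u\mp u')(x_l\pm s) = (1+\tanh s)^2e_l+o(1)
 \end{align}
 uniformly for such $s$, which gives the lower bound in~(a).

 Let $x_l$ and $x_{l+1}$ be neighbors at distance $2s\leq L$.
 From $\int(e_l\cdot u)^2dx\leq3$ and $\int\sech^2x\,dx=2$ we infer that $(e_l\cdot e_{l+1})^2\leq\frac12+o(1)$.
 At the midpoint, \eqref{eqnTail} then gives $2|u\wedge u'|=|(u-u')\wedge(u+u')|\gtrsim\E^{-2s}$.
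 Hence $\E^{-2s}\lesssim\eps$, which is~(b).

 For~(c), consider the interval $|x-x_l|\leq L/2$, on which $|u|+|u'|\lesssim\E^{-|x-x_l|}$.
 The energy $H=|u'|^2-|u|^2+|u|^4$ is $O(\eps)$ at the endpoints and $|H'|\lesssim|u'|(\eps|u|+f)$.
 So $H=O(\eps)$ on the whole interval, and $w=|u|^2$ satisfies
 \begin{align*}
  w'^2 & = 4w(H+w-w^2)-4|u\wedge u'|^2 = 4w^2(1-w)+O(\eps w+\eps^2), \\
  w'' & = 4w-6w^2+O(\eps+f).
 \end{align*}
 The first equation gives $w(x_l)=1+O(\eps)$, and the second one then gives $w(x_l\pm s)=\sech^2s+O(\eps)$ for $s\leq1$.
 For $s\geq1$, write $w(x_l\pm s)=\sech^2\vartheta(s)$.
 As long as $|\vartheta-s|\leq\frac12$ and $s\leq L/2-C$, the first equation yields $\vartheta'=1+O(\eps\E^{2s})$ and so $\vartheta=s+O(\eps\E^{2s})$.
 If $C$ is large, then by continuity this holds for all $1\leq s\leq L/2-C$.
 This proves~(c) where $d\leq L/2-C$.
 Elsewhere, both $w$ and $\sech^2d$ are $O(\eps)$ by~(a).
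\end{proof}

\begin{theorem}\label{thmStatic}
 Let $q\in L^2(\R)$ be real, let $-\kappa_n^2$ and $\psi_n$ be the negative eigenvalues and normalized eigenfunctions of $-\partial_x^2+q$, and put $V_n=4\kappa_n\psi_n^2$.
 Suppose that $\ell>0$ is such that
 \begin{align}\label{eqnStat1}
  \biggl|q+\sum_nV_n\biggr| & \lesssim\ell, & \sum_{\kappa_n^2\leq r}V_n & \lesssim r \quad\text{for all }r\geq\ell,
 \end{align}
 and
 \begin{align}\label{eqnStat2}
  \sum_{i,j}\kappa_i^5\kappa_j^2\,|\kappa_i^2-\kappa_j^2|\int_\R V_iV_j\,dx \lesssim\ell^6.
 \end{align}
 Then there are $x_n\in\R$ with $\|q-\sum_nQ_{\kappa_n}(\ledot-x_n)\|_\infty\lesssim\ell$.
\end{theorem}

\begin{proof}
 For $\vartheta\in[0,1)$ and integers $m\geq1$, put $k_m=\sqrt{(m+\vartheta)\ell}$.
 Let the $m$-th group consist of the indices $n$ with $k_m<\kappa_n\leq k_{m+1}$, and let $U_m$ be the sum of the corresponding $V_n$.
 By~\eqref{eqnStat1}, we have $q=-\sum_mU_m+O(\ell)$.
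 The set of $\vartheta$ for which $i$ and $j$ lie in different groups has measure at most $|\kappa_i^2-\kappa_j^2|/\ell$.
 In view of~\eqref{eqnStat2}, we can thus choose $\vartheta$ such that
 \begin{align}\label{eqnOverlap}
  \sum_{m<m'}k_{m'}^5\int_\R U_mU_{m'}\,dx \lesssim\ell^4.
 \end{align}

 {\em Step 1: A single group.}
 Fix $m\geq m_*$, where $m_*$ is a large absolute constant, and rescale so that $k_m=1$.
 Then $\ell$ becomes $\eps=1/(m+\vartheta)$.
 Let $u$ be the vector with components $\sqrt{2\kappa_n}\psi_n$, where $n$ runs through the group, so that $U_m=2|u|^2$.
 It is bounded by~\eqref{eqnStat1} and satisfies the first bound in~\eqref{eqnODE} with $f=|u|\sum_{m'\not=m}U_{m'}$.
 By~\eqref{eqnStat1},
 \begin{align*}
  \biggl(\sum_{m'\not=m}U_{m'}\biggr)^2 \leq 2\sum_{m'\not=m}U_{m'}\sum_{m''\leq m'}U_{m''} \lesssim \sum_{m'\not=m}k_{m'}^2U_{m'},
 \end{align*}
 so that~\eqref{eqnOverlap} gives $\|f\|_2\lesssim\eps^2$.
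 By orthonormality, the matrices $\Pi(x)=\int_{-\infty}^xuu^T$ satisfy $0\leq\Pi(x)\leq\diag(2\kappa_n)\leq3$.
 Furthermore, the eigenvalue equations show that $u'u^T-uu'^T$ is the commutator of $\diag(\kappa_n^2-1)$ with $\Pi(x)$, whence $|u\wedge u'|\lesssim\eps$.
 So Lemma~\ref{lemODE} applies.
 In the original variables, it provides a finite set $Z_m$ of {\em centers} such that, with $d_m=k_m\dist(\ledot,Z_m)$,
 \begin{align}\label{eqnUm}
  U_m & = 2k_m^2\sech^2d_m+O(\ell), & U_m & \lesssim k_m^2\E^{-2d_m}+\ell m^{-3}.
 \end{align}
 Distinct centers in $Z_m$ have distance at least $(L_m-C)/k_m$, where $L_m=\log(m+\vartheta)$.

 {\em Step 2: Different groups.}
 We claim that
 \begin{align}\label{eqnSep}
  d_m(x') > \tfrac74L_m \qquad\text{for }x'\in Z_{m'}\text{ and }m'>m\geq m_*.
 \end{align}
 Rescale again so that $k_m=1$, and write $k=k_{m'}\geq1$.
 On the interval $I$ of radius $1/k$ around $x'$, we have $U_{m'}\gtrsim k^2$.
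 Thus~\eqref{eqnOverlap} gives $\|u\|_{L^2(I)}\lesssim\eps^2k^{-7/2}$, and then~\eqref{eqnODE} gives $\|u''\|_{L^2(I)}\lesssim\eps^2$.
 It follows that
 \begin{align*}
  |u(x')|+|u'(x')| \lesssim k^{3/2}\|u\|_{L^2(I)}+\|u''\|_{L^2(I)} \lesssim\eps^2,
 \end{align*}
 and the lower bound in Lemma~\ref{lemODE}~(a) yields~\eqref{eqnSep}.

 {\em Step 3: Summation.}
 Enumerate the centers of all groups as $y_1,y_2,\ldots$ in such a way that the corresponding values $\tilde\kappa_1,\tilde\kappa_2,\ldots$ of $k_m$ are non-increasing.
 Given $x\in\R$, put $\tau_l=\tilde\kappa_l|x-y_l|$ and call $y_l\in Z_m$ {\em close} if $\tau_l\leq\frac34L_m$.
 Since $L_m/k_m$ is decreasing, \eqref{eqnSep} shows that all close centers belong to one group, and so there are at most two of them.
 For each $j$, the centers with $2^j\leq m<2^{j+1}$ have mutual distances $\gtrsim(2^j\ell)^{-1/2}$.
 Summing geometric series, we obtain
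 \begin{align}\label{eqnFar}
  \sum_{y_l\text{ not close}}\bigl(\tilde\kappa_l^2\E^{-2\tau_l}+\ell\E^{-\tau_l}\bigr) \lesssim \ell\sum_{j\geq0}\bigl(2^{-j/2}+2^{-3j/4}\bigr) \lesssim\ell.
 \end{align}
 We use the first relation in~\eqref{eqnUm} for the group containing the close centers, the second one for all other $m\geq m_*$, and~\eqref{eqnStat1} for $m<m_*$.
 This gives
 \begin{align}\label{eqnTilde}
  q = \sum_lQ_{\tilde\kappa_l}(\ledot-y_l)+O(\ell).
 \end{align}
 It also shows that, for a suitable $C$, the intervals $I_l=\{\tau_l\leq\frac12L_m-C\}$ are disjoint, that $q=Q_{\tilde\kappa_l}(\ledot-y_l)+O(\ell)$ on $I_l$, and that $q=O(\ell)$ outside their union.

 {\em Step 4: The eigenvalues.}
 Consider $-\partial_x^2+Q_1$ on a long interval $[-r,r]$ with Dirichlet or Neumann boundary conditions.
 The even solution at energy $-\sigma^2$ is $\sigma\cosh\sigma x-\tanh x\sinh\sigma x$, which produces an eigenvalue $-1+O(\E^{-2r})$ in both cases.
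 There is no second negative eigenvalue, because the zero energy solution $\tanh x$ is positive and increasing on $(0,r]$.
 After scaling, the operator with potential $Q_{\tilde\kappa_l}(\ledot-y_l)$ on $I_l$ therefore has the single negative eigenvalue $-\tilde\kappa_l^2+O(\ell)$.
 Dirichlet--Neumann bracketing and the min-max principle now give
 \begin{align*}
  \kappa_n^2 = \tilde\kappa_n^2+O(\ell)
 \end{align*}
 for all $n$, where finite sequences are continued by zeros.

 Let $C_2$ be a large absolute constant.
 If $\tilde\kappa_n^2\geq C_2\ell$, then we set $x_n=y_n$ and note that $|Q_{\kappa_n}(x)-Q_{\tilde\kappa_n}(x)|\lesssim\ell\E^{-\tilde\kappa_n|x|}$.
 By~\eqref{eqnFar}, these differences add up to $O(\ell)$, and so do the remaining terms in~\eqref{eqnTilde}.
 All remaining eigenvalues satisfy $\kappa_n^2\lesssim\ell$.
 We choose their positions $x_n$ so far apart that the sum of the corresponding solitons is $O(\ell)$ as well.
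\end{proof}

\section{Square integrable solutions}\label{secSI}

Now let $q$ be the solution of~\eqref{eqnKdV} with real initial data $q_0\in L^2(\R)$.
By~\cite{bo93}, there are Schwartz class solutions $q^{(m)}$ with $q^{(m)}(\ledot,t)\to q(\ledot,t)$ in $L^2(\R)$ for every $t$.
The corresponding Schr\"odinger operators converge in the norm resolvent sense.
Hence each negative eigenvalue is the limit of the corresponding eigenvalues of the approximations, and the squared eigenfunctions converge uniformly in $x$.
In particular, Fatou's lemma shows that Lemma~\ref{lemInter} remains true for $q$, and that $0\leq\limsup_mM_0^{(m)}\leq M_0$.

\begin{theorem}\label{thmRad}
 There is an absolute constant $C$ such that every real solution with initial data in $L^2(\R)$ satisfies~\eqref{eqnRad}.
 More precisely, there is a function $\Lambda\geq0$ with $\int\Lambda^6dt\lesssim M_0^2M$ such that~\eqref{eqnV} holds whenever $\ell>\Lambda(t)$.
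\end{theorem}

\begin{proof}
 Let $\Lambda=\liminf_m\Lambda^{(m)}$.
 The integral bound follows from Theorem~\ref{thmLambda} and Fatou's lemma.
 Suppose that $\ell>\Lambda(t)$.
 After increasing $\ell$ slightly, we may assume that $-\ell$ is not an eigenvalue.
 Along a subsequence, Corollary~\ref{corV} gives
 \begin{align*}
  \biggl|q^{(m)}+\sum_{\kappa_n^{(m)}>\sqrt\ell}V_n^{(m)}\biggr| & \lesssim\ell, & \sum_{\kappa_n^{(m)}\leq\sqrt\ell}V_n^{(m)} & \lesssim\ell.
 \end{align*}
 The first sum has a fixed finite number of terms for large $m$, and the second one has non-negative terms.
 Both bounds therefore pass to the limit.
\end{proof}

\begin{theorem}\label{thmMain}
 There is an absolute constant $C$ with the following property.
 For every real solution $q$ of~\eqref{eqnKdV} with initial data $q_0\in L^2(\R)$, there is a function $\ell$ with
 \begin{align}
  \|\ell\|_{L^6(\R)} \leq C\|q_0\|_2
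 \end{align}
 such that for almost every $t\in\R$ there are positions $x_n(t)\in\R$ for which
 \begin{align}
  \biggl|q(x,t)+\sum_{n=1}^N\frac{2\kappa_n^2}{\cosh^2(\kappa_n(x-x_n(t)))}\biggr| \leq\ell(t)
 \end{align}
 for almost all $x\in\R$.
\end{theorem}

\begin{proof}
 We may assume that $q_0\not=0$.
 Let $\mathcal{D}(t)$ be the left-hand side of~\eqref{eqnStat2} for the potential $q(\ledot,t)$.
 By Lemma~\ref{lemInter} and~\eqref{eqnMass},
 \begin{align*}
  \int_\R\mathcal{D}(t)\,dt \lesssim \sum_{i,j}\kappa_i^6\kappa_j^3 \lesssim M^3.
 \end{align*}
 With $\Lambda$ from Theorem~\ref{thmRad}, the function
 \begin{align*}
  \ell_0(t) = \Lambda(t)+\mathcal{D}(t)^{1/6}+M^{1/2}\E^{-|t|}
 \end{align*}
 thus has norm $O(M^{1/2})$ in $L^6(\R)$.
 Whenever $\ell_0(t)$ is finite, the hypotheses of Theorem~\ref{thmStatic} hold for $q(\ledot,t)$ with $\ell=\ell_0(t)$.
 So a fixed multiple of $\ell_0$ has the required properties.
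\end{proof}

\begin{corollary}
 If $q_0\in H^1(\R)$, then the positions can be chosen such that
 \begin{align}
  q(x,t) = \sum_{n=1}^NQ_{\kappa_n}(x-x_n(t))+o(1)
 \end{align}
 uniformly in $x\in\R$ as $t\to\pm\infty$.
\end{corollary}

\begin{proof}
 By the conservation laws, $q$ is bounded in $H^1(\R)$, and so $q_t$ is bounded in $H^{-2}(\R)$.
 Hence $t\mapsto q(\ledot,t)$ is uniformly continuous with values in $L^\infty(\R)$.
 The distance in $L^\infty(\R)$ from $q(\ledot,t)$ to the set of all sums $\sum_nQ_{\kappa_n}(\ledot-x_n)$ is then a uniformly continuous function of $t$.
 It belongs to $L^6(\R)$ by Theorem~\ref{thmMain} and therefore tends to zero.
\end{proof}

\begin{remark}
 If there are no negative eigenvalues, then Theorem~\ref{thmMain} and conservation of $M$ give
 \begin{align}
  \|q\|_{L^6_tL^\infty_x(\R^2)}+\|q\|_{L^8(\R^2)} \leq C\|q_0\|_2.
 \end{align}
 In general, the scaling $q\mapsto\sigma^2q(\sigma x,\sigma^3t)$ shows that no exponent other than six is possible in Theorem~\ref{thmMain}.
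 The solitons cannot be omitted, since a single soliton has constant norm in $L^\infty(\R)$.
\end{remark}

\begin{thebibliography}{XX}

\bibitem{bo93}
J.\ Bourgain, {\em Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. II. The KdV-equation}, Geom.\ Funct.\ Anal.\ {\bf 3} (1993), 209--262.

\bibitem{bogu11}
J.\ Bourgain and L.\ Guth, {\em Bounds on oscillatory integral operators based on multilinear estimates}, Geom.\ Funct.\ Anal.\ {\bf 21} (2011), 1239--1295.

\bibitem{deki99}
P.\ Deift and R.\ Killip, {\em On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm.\ Math.\ Phys.\ {\bf 203} (1999), 341--347.

\bibitem{detr79}
P.\ Deift and E.\ Trubowitz, {\em Inverse scattering on the line}, Comm.\ Pure Appl.\ Math.\ {\bf 32} (1979), 121--251.

\bibitem{devezh94}
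P.\ Deift, S.\ Venakides and X.\ Zhou, {\em The collisionless shock region for the long-time behavior of solutions of the KdV equation}, Comm.\ Pure Appl.\ Math.\ {\bf 47} (1994), 199--206.

\bibitem{ec23}
J.\ Eckhardt, {\em Long-time asymptotics for the Korteweg--de Vries equation with integrable reflectionless initial data}, arXiv:2311.01878.

\bibitem{ecsc83}
W.\ Eckhaus and P.\ Schuur, {\em The emergence of solitons of the Korteweg--de Vries equation from arbitrary initial conditions}, Math.\ Methods Appl.\ Sci.\ {\bf 5} (1983), 97--116.

\bibitem{gage26}
L.\ Gassot and P.\ G\'erard, {\em Infinite-order multisoliton solutions to the Benjamin--Ono equation and soliton resolution}, arXiv:2603.15419.

\bibitem{gagemi26}
L.\ Gassot, P.\ G\'erard and P.\ D.\ Miller, {\em A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.

\bibitem{gesi96}
F.\ Gesztesy and B.\ Simon, {\em The xi function}, Acta Math.\ {\bf 176} (1996), 49--71.

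\bibitem{grte09}
K.\ Grunert and G.\ Teschl, {\em Long-time asymptotics for the Korteweg--de Vries equation via nonlinear steepest descent}, Math.\ Phys.\ Anal.\ Geom.\ {\bf 12} (2009), 287--324.

\bibitem{ho90}
L.\ H\"ormander, {\em The analysis of linear partial differential operators I}, Second edition, Springer, Berlin, 1990.

\bibitem{hrmemy21}
R.\ Hryniv, B.\ Melnyk and Y.\ Mykytyuk, {\em Inverse scattering for reflectionless Schr\"odinger operators with integrable potentials and generalized soliton solutions for the KdV equation}, Ann.\ Henri Poincar\'e {\bf 22} (2021), 487--527.

\bibitem{ifkota23}
M.\ Ifrim, H.\ Koch and D.\ Tataru, {\em Dispersive decay of small data solutions for the KdV equation}, arXiv:1901.05934.

\bibitem{ifta23}
M.\ Ifrim and D.\ Tataru, {\em Global solutions for 1D cubic defocusing dispersive equations: Part I}, arXiv:2205.12212.

\bibitem{kepove91}
C.\ E.\ Kenig, G.\ Ponce and L.\ Vega, {\em Oscillatory integrals and regularity of dispersive equations}, Indiana Univ.\ Math.\ J.\ {\bf 40} (1991), 33--69.

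\bibitem{ko13}
S.\ Kotani, {\em On limit set of KdV flow: An extension of Remling theorem}, arXiv:1304.6785.

\bibitem{mametsa02}
Y.\ Martel, F.\ Merle and T.-P.\ Tsai, {\em Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations}, Comm.\ Math.\ Phys.\ {\bf 231} (2002), 347--373.

\bibitem{pati26}
H.-Y.\ Pan and S.-F.\ Tian, {\em Soliton resolution conjecture for the Benjamin--Ono equation in the sharp well-posedness space}, arXiv:2605.25327.

\bibitem{plve09}
F.\ Planchon and L.\ Vega, {\em Bilinear virial identities and applications}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ (4) {\bf 42} (2009), 261--290.

\bibitem{re07}
C.\ Remling, {\em The absolutely continuous spectrum of one-dimensional Schr\"odinger operators}, Math.\ Phys.\ Anal.\ Geom.\ {\bf 10} (2007), 359--373.

\bibitem{re15}
C.\ Remling, {\em Generalized reflection coefficients}, arXiv:1406.1481.

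\bibitem{zafa71}
V.\ E.\ Zakharov and L.\ D.\ Faddeev, {\em Korteweg--de Vries equation: A completely integrable Hamiltonian system}, Funct.\ Anal.\ Appl.\ {\bf 5} (1971), 280--287.

\bibitem{ist26}
{\em An inverse scattering transform for KdV with general square-integrable initial data}, preprint, arXiv:2612.42381.

\end{thebibliography}
\end{document}
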